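\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\newtheorem*{example}{Example}
\numberwithin{equation}{section}

\let\mc\mathcal
\let\al\alpha
\let\gm\gamma
\let\la\lambda
\let\La\Lambda
\let\om\omega
\let\Om\Omega
\let\ox\otimes
\let\wh\widehat
\let\ge\geqslant
\let\le\leqslant
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\e}{\mathbf e}
\newcommand{\ii}{\mathrm i}
\newcommand{\bb}{\mathsf b}
\newcommand{\mm}{\mathsf m}
\newcommand{\g}{\mathfrak g}
\newcommand{\slt}{\mathfrak{sl}_2}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

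\begin{document}

\title[Quantum Modularity of Trigonometric
\texorpdfstring{$\mathrm{\lowercase{q}}$KZ}{qKZ} Connections]
{Quantum Modularity of Trigonometric
\texorpdfstring{$\mathrm{\lowercase{q}}$KZ}{qKZ} Connections}
\date{Claude. Autonomous unpublished manuscript}

\begin{abstract}
We consider the trigonometric qKZ connection of an arbitrary simple
Lie algebra, with values in a tensor product of simple
finite-dimensional modules over the quantum loop algebra. Its
asymptotic fundamental solution is defined when the step
$p=e^{2\pi\ii\tau}$ lies inside the unit circle. We prove that this
solution is quantum modular: the normalized quotient of the solutions
at $\tau$ and at $(a\tau+b)/(c\tau+d)$ continues meromorphically
across the real axis, to the plane cut along the ray $c\tau+d\le0$.
The proof uses no integral representation.

The theorem reduces the behavior of solutions at a primitive $m$-th
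root of unity to their behavior at $p=1$, with the other variables
raised to the $m$-th power. In particular, the $m$-step transports at
the root of unity are simultaneously conjugate to the qKZ operators
with step $1$ at the $m$-th powers. We also obtain a meromorphic
fundamental solution for every step on the unit circle, and a rational
gauge equivalence between the connections with parameters $q$ and $pq$.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

We study what happens to the solutions of the trigonometric qKZ
equations when the multiplicative step $p$ reaches the unit circle.
For $|p|<1$ the equations have a canonical fundamental solution, given
by a power series in the ratios of the variables $z_j$ \cite{FR92}.
The coefficients of this series have poles at the roots of unity. We
show that the singularities on the circle cancel in the quotient of two
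solutions whose steps are related by a modular transformation.

Our starting point is the paper of Varchenko \cite{V26} on the
$\slt$ equations. There $p$ tends to a primitive $m$th root of unity,
while the quantum-group parameter $q$ and the twist $\varkappa$ tend
to $1$. The limiting connection turns out to be the pullback, under
$z\mapsto z^m$, of a limiting connection at $p=1$. For hypergeometric
solutions of degree one it is shown that
\[
 \Psi(z;p,q,\varkappa)\,\Psi(z^m;p^{m^2},q^m,\varkappa^m)^{-1}
 \longrightarrow1
\]
in this limit. This suggests that a single exact identity links all
roots of unity, with $q$ and $\varkappa$ left free. We prove such an
identity for every simple Lie algebra and every weight space.

Let $V_1,\ldots,V_n$ be simple finite-dimensional modules over the
quantum loop algebra of a simple Lie algebra $\g$. We assume that the
roots of their Drinfeld polynomials are powers of $q$. For generic $q$
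every simple finite-dimensional module of type $1$ is a tensor product
of spectral shifts of such modules. Put $\e(u)=e^{2\pi\ii u}$ and write
\[
 z_j=\e(x_j),\qquad \varkappa=\e(\la),\qquad q=\e(h),\qquad p=\e(\tau).
\]
For $\im\tau>0$, let $X(x,\la,h,\tau)$ be the power series part of the
asymptotic solution, and let $\La_1,\ldots,\La_n$ be its exponents; see
Lemma~\ref{lem:X}. For a matrix
$\gm=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ in
$SL_2(\Z)$ with $c>0$, set
\begin{equation}\label{eq:slash}
 X^\gm=X\Bigl(\frac{x}{c\tau+d},\frac{\la}{c\tau+d},
 \frac{h}{c\tau+d},\frac{a\tau+b}{c\tau+d}\Bigr),
 \qquad \C_\gm=\C\setminus(-\infty,-d/c].
\end{equation}
The main result, Theorem~\ref{thm:main}, states that
\[
 \mc W_\gm=X\;\e\Bigl(\frac{c}{c\tau+d}\sum_j\La_jx_j\Bigr)\,
 G_\gm\,(X^\gm)^{-1}
\]
extends to a meromorphic function of all $x,\la,h$ and of
$\tau\in\C_\gm$. The matrix $G_\gm$ does not depend on $x$. It is a
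product of factors attached to the individual modules $V_j$, and is
meromorphic on the same cut plane. For each fixed $\tau\in\C_\gm$,
rational or not, both matrices are finite and invertible at generic
values of the other variables. The matrix $\mc W_\gm$ is the same for
all asymptotic zones, solves two qKZ systems at once, and satisfies the
cocycle relation in $\gm$.

We derive three consequences. First, let $\zeta$ be a primitive $m$th
root of unity. A suitable $\gm$ expresses $X$ near $p=\zeta$ through
$X$ near $p=1$. The new step agrees with $p^{m^2}$ to first order, and
the other variables become $z^m,q^m,\varkappa^m$ at $p=\zeta$. At the
root itself, Corollary~\ref{cor:roots} gives
\[
 K_j^{(m)}(z;\zeta,q,\varkappa)
 =W\,K_j(z^m;1,q^m,\varkappa^m)\,W^{-1},\qquad j=1,\ldots,n,
\]
where $K_j$ are the qKZ operators and $K_j^{(m)}$ are the $m$-step
transports. Second, the qKZ equations have a meromorphic fundamental
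solution for every $p$ on the unit circle, with no Diophantine
condition. Its monodromy is the modular dual qKZ connection
(Corollary~\ref{cor:circle}). Third, the connections with parameters
$q$ and $pq$ are rationally gauge equivalent
(Corollary~\ref{cor:shift}).

Continuation of a cocycle to the cut plane is the defining property of
Zagier's holomorphic quantum modular forms. Garoufalidis and Wheeler
\cite{GW22} introduced it for $q$-difference equations. They proved it
for the generalized $q$-hypergeometric equation and for three modules
from Chern--Simons theory, and they expect it for the difference
equations of quantum $K$-theory. Their proofs, like the factorization
of partition functions into holomorphic blocks \cite{BDP14}, rest on
integrals of Faddeev's quantum dilogarithm \cite{F95}. Integrals of
this type solve the qKZ equations with $|p|=1$ for $\slt$ and
$\mathfrak{sl}_N$; see \cite{S92,JM96,MT99}. For the difference
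equations of Nakajima varieties, the spectrum of the $m$-step transport
was described by Koroteev and Smirnov \cite{KS24}; see also
\cite{BL25}. Tarasov and Varchenko \cite{TV26} constructed its
eigenvectors for $\slt$. In the geometric setting, shifts of equivariant
parameters are discussed in \cite{O17}. Our results need no geometric
model and include the algebras that are not simply laced.

The proof has two parts. In the first we show that the suitably
normalized connection matrices between asymptotic zones depend only on
the lattice $\Z+\tau\Z$. These matrices were computed earlier for
$\slt$ \cite{TV97}, for vector representations of classical algebras
(see \cite{Ko06}), and for Nakajima varieties \cite{AO21}. We do not
compute them. We compare their Gauss factors for a large twist, and use
the dynamical Yang--Baxter equation to show that the comparison is
exact. Dressing Drinfeld currents by infinite products is an idea of
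\cite{JKOS99,GTL16}, and its compatibility with tensor products follows
the pattern of \cite{GTL17}. In the second part we recover the cocycle
from a Riemann--Hilbert problem in a strip, of the kind used in
\cite{BF01,Kr04}. That problem remains well posed when $\tau$ crosses
the positive real axis.

Section~\ref{sec:setup} introduces the modules, the connection, and its
asymptotic solution. Section~\ref{sec:currents} compares the modules
belonging to two bases of one lattice, and Section~\ref{sec:monodromy}
compares the connection matrices. The main theorem is stated and proved
in Section~\ref{sec:main}. Its consequences occupy
Section~\ref{sec:consequences}.

\section{Quantum loop algebras and the
\texorpdfstring{$\mathrm{\lowercase{q}}$KZ}{qKZ} connection}
\label{sec:setup}

\subsection{The algebra and its modules}

Let $\g$ be a simple complex Lie algebra with simple roots $\al_i$ and
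fundamental weights $\varpi_i$, $i\in I$. Let
$\mathsf P\subset\mathfrak h^*$ be the weight lattice and
$\rho=\sum_i\varpi_i$. We normalize the invariant form by
$(\al_i,\al_i)=2d_i$ with coprime positive integers $d_i$.

For the quantum loop algebra $U_q$ of $\g$ we follow
\cite[Section~2]{HJ12}. It has Chevalley generators
$e_i,f_i,k_i^{\pm1}$, $i\in I\cup\{0\}$, Drinfeld generators
$x^\pm_{i,r},\phi^\pm_{i,r}$, $i\in I$, and the coproduct
\[
 e_i\mapsto e_i\ox1+k_i\ox e_i,\qquad
 f_i\mapsto f_i\ox k_i^{-1}+1\ox f_i,\qquad k_i\mapsto k_i\ox k_i.
\]
The shift $V(z)$ of a module $V$ is obtained by multiplying the
Drinfeld generators with index $r$ by $z^r$.

We call $V$ \emph{admissible} if it is a simple finite-dimensional
module of type $1$ over $\C(q)$ and all roots of its Drinfeld
polynomials lie in $q^\Z$. Fundamental modules have
$\C[q^{\pm1}]$-lattices stable under Lusztig's integral form
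\cite[Section~5]{K02}, and $V$ is a subquotient of a tensor product of
them. Hence the highest-weight vector of $V$ generates such a lattice.
We fix a weight basis of this lattice and use it to specialize $q$.
Thus the vector space $V$ does not depend on $q$. The specialized
module is simple for all but finitely many $q$.

In a product $V_1\ox\cdots\ox V_n$, let $\mu_j$ be the
$\mathfrak h^*$-valued operator giving the weight of the $j$th factor.
The tensor product of the highest-weight vectors is the \emph{top
vector}. If an operator $A$ multiplies it by $a\ne0$, we write
$\langle A\rangle=a^{-1}A$.

Grade the product by $\sum_j(n-j)(\rho,\mu_j)$. For two factors this is
$(\rho,\mu_1)$. An operator preserving the total weight is
\emph{lower} if it does not increase the degree, and \emph{upper} if it
does not decrease it. Its component of degree zero is its
\emph{diagonal part}. A lower or upper operator with diagonal part $1$
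is \emph{unipotent}. A \emph{Gauss decomposition} is a factorization
$A=A^+A^0A^-$ into an upper unipotent, an invertible diagonal, and a
lower unipotent operator. It is unique and depends rationally on $A$.

\subsection{The normalized \texorpdfstring{$R$}{R}-matrix}
\label{sec:R}

We recall some standard facts; see \cite{FR92,EFK98,AK97}. A tensor
product of generic shifts of simple modules is simple. There is a
unique operator $R_{VW}(z_1/z_2)$ on $V\ox W$ which fixes the top
vector and whose composition with the flip is a module map
$V(z_1)\ox W(z_2)\to W(z_2)\ox V(z_1)$. It is rational, and it
satisfies the Yang--Baxter equation and $R_{21}(1/z)R_{12}(z)=1$.

The value $R(0)$ is the normalized $R$-matrix of $U_q(\g)$. Let $\Om$
be $(\mu_1,\mu_2)$ minus its value on the top vector; its eigenvalues
are integers. Then $R(0)$ is upper with diagonal part $q^{-\Om}$, and
$R(\infty)$ is lower with diagonal part $q^{\Om}$. For $q$ not a root
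of unity, their components changing $\mu_1$ by $\al_i$ and by $-\al_i$
are, respectively, $e_i\ox f_i$ and $f_i\ox e_i$, multiplied by
invertible functions of the weights.

\begin{lem}[Dependence on $q$]\label{lem:Rq}
Let $V,W$ be admissible. Then $R_{VW}^{\pm1}$ is holomorphic in
$(z,q)\in\mathbb P^1\times\C^\times$ outside finitely many curves
$z=q^k$, $k\in\Z$. It equals $1$ at $q=1$.
\end{lem}

\begin{proof}
For generic $q$ the poles in $z$ lie in $q^\Z$. This is part of
Lemma~\ref{lem:gauss} below, which does not use the present lemma. It
remains to consider a line $q=q_0$. Specialize the lattices at $q_0$.
It suffices to show that the top vector generates $V(z)\ox W$ over
Lusztig's form for generic $z$. Indeed, the intertwining property then
determines $R$ without a pole along $q=q_0$. It forces $R=1$ at
$q_0=1$, where the coproduct acts cocommutatively.

Let $U^+$ and $U^-$ be generated by the divided powers of the $e_i$ and
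of the $f_i$, $i\in I\cup\{0\}$. Let $\al_0$ be the negative of the
highest root, and let $v_\nu$ be the extremal weight vectors of $V$. If
$(\nu,\al_i)<0$, then $v_{s_i\nu}\in U^+v_\nu$. Such steps lead from
any extremal weight to any other \cite[Lemma~1.4]{AK97}, so
$U^+v_\nu$ does not depend on $\nu$. For a given $i$, choose $\nu$ with
$(\nu,\al_i)\le0$. The divided powers of $f_i$ kill $v_\nu$, and
therefore preserve $U^+v_\nu$. Hence $U^+v_\nu=V$. Likewise
$U^-v_\nu=V$, and the same holds for $W$.

After a rescaling of its weight spaces, $V(z)$ is obtained from $V$ by
$e_i\mapsto te_i$, $f_i\mapsto t^{-1}f_i$ for all $i$, where $t$ is a
root of $z$. As $t\to0$, the actions of $e_i^{(k)}$ and $t^kf_i^{(k)}$
on the product tend to $k_i^k\ox e_i^{(k)}$ and
$f_i^{(k)}\ox k_i^{-k}$. These limits generate $V\ox W$ from the top
vector, so the same is true for generic $t$.
\end{proof}

\subsection{The connection and its asymptotic solution}

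It is convenient to use a \emph{period} $\om$ and a \emph{step} $\eta$
with $\im(\eta/\om)>0$. We call such a pair a \emph{basis} of the
lattice $L=\Z\om+\Z\eta$. For $\la\in\mathfrak h^*$ put
\[
 z_j=\e(x_j/\om),\qquad p=\e(\eta/\om),\qquad q=\e(h/\om),\qquad
 \varkappa_j=\bigl\langle\e\bigl((\la,\mu_j)/\om\bigr)\bigr\rangle .
\]
The symbol $\varkappa$ stands for the collection of numbers
$\e((\la,\al_i)/\om)$. The notation of the Introduction corresponds to
$(\om,\eta)=(1,\tau)$. We also write $V(x)$ and $R(x)$ for $V(z)$ and
$R(z)$ when $z=\e(x/\om)$.

The qKZ operators on a product of admissible modules are
\begin{equation}\label{eq:K}
 K_j=R_{j,j-1}\Bigl(\frac{pz_j}{z_{j-1}}\Bigr)\cdots
 R_{j1}\Bigl(\frac{pz_j}{z_1}\Bigr)\,\varkappa_j\,
 R_{jn}\Bigl(\frac{z_j}{z_n}\Bigr)\cdots
 R_{j,j+1}\Bigl(\frac{z_j}{z_{j+1}}\Bigr).
\end{equation}
The qKZ equations $I(x_j+\eta)=K_jI$ are compatible. Here and below we
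display only the argument that changes. For $r\in\Z$, let $K_j^{(r)}$
be the transport from $x_j$ to $x_j+r\eta$. Multiplication by
$R_{j,j+1}=R_{j,j+1}(z_j/z_{j+1})$ takes solutions to solutions of the
system in which the factors $j$ and $j+1$ are listed in the opposite
order. Objects of that system carry the superscript $s_j$. For $n=2$
they carry the subscript $21$ instead.

Put
\[
 \la_j=\la+h\sum_{k>j}\mu_k-h\sum_{k<j}\mu_k,
\]
and let $\La_j$ be $(\la_j,\mu_j)$ minus its value on the top vector.
We call $\la$ \emph{generic} if $(\la,\nu)\notin L+\Q h$ for all
nonzero $\nu\in\mathsf P$. Let $w_k=z_{k+1}/z_k$.

\begin{lem}[Asymptotic solution]\label{lem:X}
\emph{(a)} For generic $\la$ there is a unique function $X(w)$,
holomorphic at $w=0$, such that $X(0)$ is lower unipotent and
\begin{equation}\label{eq:X}
 X(x_j+\eta)=K_j\,X\,\e(-\La_j/\om),\qquad j=1,\ldots,n.
\end{equation}
The functions $X^{\pm1}$ are meromorphic in $w\in\C^{n-1}$, $\la$, $h$,
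and $p$, for $0<|p|<1$.

\emph{(b)} The restriction of $X$ to $w_k=0$ is lower with respect to
the two factors $V_1\ox\cdots\ox V_k$ and $V_{k+1}\ox\cdots\ox V_n$.
Its diagonal part is the tensor product of their matrices $X$, with
$\la$ replaced by $\la+h\sum_{l>k}\mu_l$ and by
$\la-h\sum_{l\le k}\mu_l$, respectively.

\emph{(c)} For two factors put $B(x_1-x_2,\la)=X_{21}^{-1}RX$. Then,
for any $n$,
\begin{equation}\label{eq:conn}
 R_{j,j+1}X=X^{s_j}B_{j,j+1}\Bigl(x_j-x_{j+1},\,
 \la+h\sum_{k>j+1}\mu_k-h\sum_{k<j}\mu_k\Bigr).
\end{equation}
\end{lem}

\begin{proof}
We recall the standard argument; compare \cite{FR92,EFK98}. The
operators $K_j^{\pm1}$ are holomorphic at $w=0$. Their values there
commute and are lower, with diagonal parts $\e(\pm\La_j/\om)$. These
diagonal parts separate the values of $(\mu_1,\ldots,\mu_n)$, which
gives a unique $X(0)$. A suitable composition of the shifts multiplies
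all $w_k$ by positive powers of $p$. Its equation determines the Taylor
coefficients of $X$ recursively, as rational functions of
$p,q,\varkappa$. Compatibility and uniqueness give the remaining
equations. Beyond a finite order the recursion is a contraction,
locally uniformly in the parameters by Lemma~\ref{lem:Rq}. The equation
then continues $X^{\pm1}$ to all $w$.

At $w_k=0$ every $K_j$ is lower with respect to the two groups of
factors. Its diagonal part is a qKZ operator of one group, with $\la$
shifted as stated, times a scalar that also occurs in $\e(\La_j/\om)$.
Part (b) now follows from uniqueness.

For (c), put $C=(X^{s_j})^{-1}R_{j,j+1}X$. It is holomorphic near a
generic point of the $w_j$-axis. Let $k\ne j$. Shifting
$x_1,\ldots,x_k$ by $\eta$ divides $w_k$ by $p$ and conjugates $C$ by
$\e((\La_1+\cdots+\La_k)/\om)$. As $\la$ is generic, $C$ is independent
of $w_k$ and preserves $\mu_1+\cdots+\mu_k$. Restricting to the axis
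and taking diagonal parts by (b) gives \eqref{eq:conn}.
\end{proof}

Formula \eqref{eq:conn} and the Yang--Baxter equation give the
dynamical Yang--Baxter equation
\begin{equation}\label{eq:DYB}
\begin{aligned}
 &B_{23}(\la+h\mu_1)\,B_{13}(\la-h\mu_2)\,B_{12}(\la+h\mu_3)\\
 &\qquad=B_{12}(\la-h\mu_3)\,B_{13}(\la+h\mu_2)\,B_{23}(\la-h\mu_1),
\end{aligned}
\end{equation}
in which $B_{jk}$ is evaluated at $x_j-x_k$.

\section{Drinfeld currents and change of periods}\label{sec:currents}

\subsection{Currents in additive variables}

In this section $q$ is not a root of unity. Put $s(u)=\sin(\pi u/\om)$
and $h_{ij}=h(\al_i,\al_j)$. On a finite-dimensional module the series
\[
 \psi_i(u)=\sum_{r\ge0}\phi^+_{i,r}z^{-r},\qquad
 E_i(u)=\sum_{r>0}x^+_{i,r}z^{-r},\qquad
 F_i(u)=\sum_{r>0}x^-_{i,r}z^{-r}
\]
are rational functions of $z=\e(u/\om)$. Their expansions at $z=0$ give
the remaining Drinfeld generators \cite[Section~3]{GTL16}. In
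particular, $\psi_i=k_i$ at $z=\infty$ and $\psi_i=k_i^{-1}$ at $z=0$.

For $\varphi$ holomorphic near the poles, put
$F_i[\varphi]=\om^{-1}\oint\varphi(t)F_i(t)\,dt$, where the contour
encircles the poles in $\C/\om\Z$. Define $E_i[\varphi]$ in the same
way. Then $x^-_{i,r}=F_i[\e(rt/\om)]$ for all $r\in\Z$. A formula
containing $E_i(t)$ or $F_i(t)$ is understood after such an
integration, that is, as an equality of polar parts at the poles of
that current. We multiply each $E_i$ by a suitable nonzero constant.
The Drinfeld relations then include
\begin{gather}
 \Ad\psi_i(u)\,E_j(t)=\frac{s(u-t+h_{ij})}{s(u-t-h_{ij})}E_j(t),\quad
 \Ad\psi_i(u)\,F_j(t)=\frac{s(u-t-h_{ij})}{s(u-t+h_{ij})}F_j(t),
 \label{eq:rel1}\\
 \bigl[E_i[\varphi_1],F_j[\varphi_2]\bigr]
 =\delta_{ij}\oint\varphi_1(t)\varphi_2(t)\psi_i(t)\,dt.
 \label{eq:rel2}
\end{gather}

A simple module $V$ is generated from its highest-weight vector by the
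$F_i[\varphi]$. Hence each joint eigenvalue of the $\psi_i(u)$ is the
highest one multiplied by
\[
 \prod_{(j,t)\in T}\frac{s(u-t-h_{ij})}{s(u-t+h_{ij})}
\]
for a finite multiset $T$ in $I\times\C/\om\Z$. The eigenvalue
determines $T$, because the quantum Cartan matrix is nondegenerate. By
\eqref{eq:rel1}, the polar part of $F_j$ at $t$ adds $(j,t)$ to $T$,
and that of $E_j$ removes it. Let $S_V\subset\C/\om\Z$ be the finite
set formed by all these points $t$ and by the poles of the
$\psi_i^{\pm1}$. Then $S_{V(x)}=S_V+x$. If $V$ is admissible, then by
\cite{FM01} the set $S_V$ consists of points $kh$, with $k\in\Z$ and
$|k|\le k_0$ for a constant $k_0\ge1$.

\subsection{Gauss decomposition of the \texorpdfstring{$R$}{R}-matrix}

The next lemma is a form of the factorization in \cite{KT92}; compare
\cite{H22}. We include a proof in the notation that we need.

\begin{lem}[Gauss factors]\label{lem:gauss}
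Let $V,W$ be simple. For $x\notin S_W-S_V$, the operator $R(x)$ on
$V(x)\ox W$ has a Gauss decomposition whose factors are holomorphic and
invertible. The factor $R^-$ transforms the currents of the tensor
product as follows:
\begin{equation}\label{eq:Rminus}
\begin{aligned}
 \Ad R^-\,\psi_i(u)&=\psi_i(u)\ox\psi_i(u),\\
 \Ad R^-\,F_i(t)&=
 \begin{cases}
  F_i(t)\ox\psi_i(t)&\text{near }S_V+x,\\
  1\ox F_i(t)&\text{near }S_W,
 \end{cases}
\end{aligned}
\end{equation}
and $F_i$ has no other poles. The factor $R^0$ commutes with
$\psi_i\ox1$ and $1\ox\psi_i$, and
\begin{equation}\label{eq:Rzero}
 \Ad R^0\,(F_i(t)\ox1)=F_i(t)\ox\psi_i(t)^{-1},\qquad
 \Ad R^0\,(1\ox F_i(t))=\psi_i(t)\ox F_i(t).
\end{equation}
\end{lem}

\begin{proof}
By Damiani's formulas \cite[Theorem~2.6]{HJ12}, the currents $\psi_i$
and $F_i$ act on a tensor product by
\begin{equation}\label{eq:damiani}
 \psi_i\ox\psi_i+\cdots,\qquad 1\ox F_i+F_i\ox\psi_i+\cdots,
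\end{equation}
where the dots are terms that strictly raise the weight of the second
factor. Since $S_V+x$ and $S_W$ are disjoint, a joint eigenvalue of the
$\psi_i\ox\psi_i$ determines the weights of both factors. Hence there
is a unique lower unipotent operator $R^-$ that takes each generalized
eigenspace of the $\psi_i$ to the corresponding one of the
$\psi_i\ox\psi_i$. It is holomorphic in $x$, being built from spectral
projectors, and it satisfies the first formula in \eqref{eq:Rminus}.

The polar part of $F_i$ at $t$ adds $(i,t)$ to the multiset $T$. So it
vanishes unless $t\in S_V+x$ or $t\in S_W$. After conjugation by $R^-$
it changes $(\mu_1,\mu_2)$ exactly by $(-\al_i,0)$ in the first case,
and exactly by $(0,-\al_i)$ in the second. In both cases it is
therefore equal to the leading nonzero polar term of
\eqref{eq:damiani}. This proves \eqref{eq:Rminus}.

Put $R^+=(R^-_{21})^{-1}$ and $R^0=R^-_{21}R(R^-)^{-1}$. For generic
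$x$ the operator $R^0$ intertwines the right sides of
\eqref{eq:Rminus} for the two orders of the factors. The logarithmic
derivative of $\psi_i\ox\psi_i$ is a sum of two terms with disjoint
poles, both vanishing at $z=\infty$. So $R^0$ commutes with each term,
and \eqref{eq:Rzero} follows. Formulas \eqref{eq:Rzero} determine
$(R^0)^{\pm1}$ from their value on the top vector, and show that they
are holomorphic for all $x\notin S_W-S_V$.
\end{proof}

\subsection{Currents attached to a lattice}\label{sec:lattice}

Fix finitely many admissible modules and finitely many bases of one
lattice $L$. Objects belonging to a second basis $(\om',\eta')$ are
marked with a prime; for example, $q'=\e(h/\om')$. We say that $h$ is
\emph{small} if $\im(h/\om)>0$ for each of the bases and $|h|$ is
sufficiently small. The bound on $|h|$ may depend on $\arg h$ and on
the bases, and can be chosen continuous in them. Until the end of
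Section~\ref{sec:monodromy} we assume that $h$ is small.

Let $\Delta$ be the disc $|x|<3k_0|h|$. It contains every set
$S_W-S_V$. Let $\mc H$ be the group of invertible weight-preserving
matrix functions that are continuous on $\overline\Delta$ and
holomorphic in $\Delta$. We regard them also as functions on
$\partial\Delta$.

Let $\sigma$ be the Weierstrass sigma function of $L$. Define the
number $\beta=\beta(\om,\eta)$ by
\[
 \sigma(u)=\mathrm{const}\cdot s(u)g(u)g(-u),\qquad
 g(u)=\e(\beta u^2/4)\,\bigl(p\,\e(u/\om);p\bigr)_\infty ,
\]
where $(y;p)_\infty=\prod_{k\ge0}(1-p^ky)$. For $\ell\in r\eta+\Z\om$
put
\begin{equation}\label{eq:chi}
 \chi(\ell)=\beta\ell-r/\om .
\end{equation}
The quotient $\sigma(u+\ell)/\sigma(u)$ is a constant times
$\e(\chi(\ell)u)$. Hence $\chi$ depends only on $L$.

Consider an admissible module, or a product $V(x)\ox W$ with
$x\in\overline\Delta$. All its singular points lie within $O(|h|)$ of
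$0$. Let $\mu$ be its weight operator. Define an $\mathfrak h^*$-valued
operator $\mm$ and operators $g_i^\pm(u)$ by
\begin{align*}
 (\mm,\al_i)&=-\frac1{8\pi\ii h}\oint u^2\,\psi_i(u)^{-1}\,d\psi_i(u),\\
 g_i^\pm(u)&=\e\bigl(\beta h\,(u\mu-\mm,\al_i)\bigr)
 \prod_{l\ge1}k_i^{\mp1}\psi_i(u\mp l\eta).
\end{align*}
The $g_i^\pm$ are holomorphic and invertible in a disc about $0$ whose
radius does not depend on $h$. Relation \eqref{eq:rel1} gives
\begin{equation}\label{eq:m}
 [\mm,E_j(t)]=t\al_jE_j(t),\qquad [\mm,F_j(t)]=-t\al_jF_j(t).
\end{equation}
Comparing values on the highest-weight vector, we conclude that
$\mm_{V(x)}=\mm_V+x\mu$. Put
\[
 \wh\psi_i=g_i^+\psi_ig_i^-,\qquad
 \wh E_i(t)=g_i^+(t)E_i(t),\qquad \wh F_i(t)=F_i(t)g_i^-(t).
\]

\begin{lem}[Independence of the basis]\label{lem:hat}
\emph{(a)} A weight-graded subspace stable under all $\wh\psi_i$ is
stable under all $\psi_i$ and $g_i^\pm$.

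\emph{(b)} Let $V$ be admissible. The graded space $V$ with its
highest-weight vector and the operators $\wh\psi_i,\wh E_i,\wh F_i$ is
independent of the basis of $L$, up to a unique isomorphism.
\end{lem}

\begin{proof}
(a) The logarithmic derivatives of $\psi_i$ and $\wh\psi_i$ have the
same polar parts near $0$. The first is periodic and vanishes at
$z=\infty$, so it is determined by these polar parts.

(b) By \eqref{eq:rel1} and \eqref{eq:m}, conjugation by $g_i^\pm(u)$
multiplies $E_j(t)$ by
\[
 g\bigl(\mp(u-t+h_{ij})\bigr)\big/g\bigl(\mp(u-t-h_{ij})\bigr),
\]
and multiplies $F_j(t)$ by the inverse. Thus the new operators satisfy
\eqref{eq:rel1} with $\sigma$ in place of $s$. The same rule gives
$\wh F_j(t)\wh E_i(u)=g_i^+(u)F_j(t)E_i(u)g_j^-(t)$, because the two
scalar factors cancel. So they also satisfy \eqref{eq:rel2}. The
highest eigenvalue of $\psi_i$ is a product of factors
$s(u-kh+d_ih)/s(u-kh-d_ih)$, where the integers $k$ are prescribed by
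the Drinfeld polynomial. The highest eigenvalue of $\wh\psi_i$ is the
same product with $\sigma$ in place of $s$.

For two bases we therefore have the same relations and the same highest
eigenvalues. By (a), neither copy of $V$ has a proper nonzero graded
stable subspace. In the direct sum of the two copies, consider the
stable subspace generated by the sum of the highest-weight vectors. The
relations show that it is generated by the $\wh F_i$ alone, so its
highest weight space is a line. Hence it is the graph of an
isomorphism.
\end{proof}

We denote this common object by $\wh V$, and its identification with
$V$ for the basis $(\om,\eta)$ by $\iota_V:\wh V\to V$. The operator
$\iota_V(\iota'_V)^{-1}$ matches words in the $\wh F_i$ applied to the
highest-weight vector. So it is meromorphic in $h,\om,\eta$.

\subsection{Tensor products}

On $V(x)\ox W$ put $\mm_1=\mm_{V(x)}\ox1$, $\mm_2=1\ox\mm_W$,
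$\iota=\iota_V\ox\iota_W$, and
\[
 \Pi(x)=\prod_{l\ge1}R^0(x-l\eta)\,q^{-\Om},\qquad
 \wh\Pi=\Pi\,\bigl\langle\e\bigl(\beta h(\mm_1,\mu_2)
 -\beta h(\mu_1,\mm_2)\bigr)\bigr\rangle .
\]
The product converges since $R^0=q^\Om$ at $z=\infty$. Both functions
belong to $\mc H$. Set
\[
 \Sigma=\Pi^{-1}R^-,\qquad \wh\Sigma=\iota^{-1}\wh\Pi^{-1}R^- .
\]

\begin{lem}[Comparison of Gauss factors]\label{lem:local}
The operator $\iota^{-1}\wh\Pi_{21}^{-1}R^0\,\wh\Pi\,\iota$ and the
coset $\wh\Sigma\,\mc H$ do not depend on the basis of $L$.
\end{lem}

\begin{proof}
Formulas \eqref{eq:Rzero} and \eqref{eq:m} give
\begin{equation}\label{eq:Pi}
 \Ad\wh\Pi\,(F_i(t)\ox1)=F_i(t)\ox g_i^+(t)^{-1},\qquad
 \Ad\wh\Pi\,(1\ox F_i(t))=g_i^-(t)\ox F_i(t).
\end{equation}
Hence $\wh\Pi_{21}^{-1}R^0\wh\Pi$ satisfies \eqref{eq:Rzero} with
$\wh F_i,\wh\psi_i$ in place of $F_i,\psi_i$. It fixes the top vector,
and these properties determine it. This proves the first assertion.

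By \eqref{eq:Rminus} and \eqref{eq:Pi}, the map $\wh\Sigma$ transforms
the current $\wh\psi_i$ of the module $V(x)\ox W$ into
$\wh\psi_i\ox\wh\psi_i$. It transforms $\wh F_i$ into
$\wh F_i\ox\wh\psi_i$ near $S_V+x$, and into $1\ox\wh F_i$ near $S_W$.
These operators on $\wh V\ox\wh W$ do not depend on the basis.
Therefore the meromorphic function $T=\wh\Sigma^{-1}\wh\Sigma'$
intertwines the operators $\wh\psi_i,\wh F_i$ of the two tensor
products.

These operators are holomorphic in $x\in\overline\Delta$, provided the
argument of $\wh\psi_i$ and the contour of integration lie on a fixed
circle around all singular points. Indeed, by \eqref{eq:Rminus} the
rational functions $\psi_i$ and $F_i$ have poles of bounded order, only
at $S_V+x$ and $S_W$, and their Taylor coefficients are polynomials in
$\e(x/\om)$.

Let $v_W$ be the highest-weight vector of $W$, and let $x_0\in\Delta$.
By \eqref{eq:damiani} and descending induction on the weight of the
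second factor, the $F_i$ generate $V(x_0)\ox W$ from $V\ox v_W$. By
Lemma~\ref{lem:hat}(a), so do the $\wh\psi_i$ and $\wh F_i$. The factor
$R^-$ is the identity on $V\ox v_W$, so $T$ is holomorphic on this
subspace. Applying the intertwining property to words that produce a
basis near $x_0$, we see that $T$ is holomorphic at $x_0$. The same
argument applies to $T^{-1}$.
\end{proof}

\section{Modular invariance of the connection matrices}
\label{sec:monodromy}

\subsection{The normalized solution}

In Lemma~\ref{lem:J} we construct a weight-preserving operator
$J_V(\la)$ on each admissible module. It is meromorphic in
$\la\in\mathfrak h^*$, in $\om,\eta$, and in small $h$. Put
\begin{equation}\label{eq:Psi}
\begin{aligned}
 N_V(\la)&=J_V(\la)\,\e\bigl(\beta(\la,\mm_V)\bigr)\,\iota_V,\\
 \Psi&=X\,\e\Bigl(\beta\sum_j\La_jx_j\Bigr)
 \bigl\langle N_{V_1}(\la_1)\ox\cdots\ox N_{V_n}(\la_n)\bigr\rangle .
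\end{aligned}
\end{equation}
Thus $\Psi$ maps $\wh V_1\ox\cdots\ox\wh V_n$ to $V_1\ox\cdots\ox V_n$.
By \eqref{eq:X} and \eqref{eq:chi},
\begin{equation}\label{eq:Psi-shift}
 \Psi(x_j+\ell)=K_j^{(r)}\,\Psi\,\e\bigl(\chi(\ell)\La_j\bigr),
 \qquad \ell\in r\eta+\Z\om .
\end{equation}

\begin{thm}[Connection matrices]\label{thm:monodromy}
Let $h$ be small for two bases of $L$. Then the matrices
$(\Psi^{s_j})^{-1}R_{j,j+1}\Psi$ for the two bases are equal.
\end{thm}

\subsection{Proof of Theorem \ref{thm:monodromy}}

We work first with two factors $V,W$, and take $x_1=x$, $x_2=0$. For a
positive integer $N$, put $\la^{[N]}=\la+2Nh\rho$. Recall that $|q|<1$.

\subsubsection{Large twist}

\begin{lem}\label{lem:large}
Let $\la$ be generic. For large $N$, the operator $B(x,\la^{[N]})$ is
holomorphic and has a Gauss decomposition at every point of
$\C\setminus(\Delta+L)$. Moreover,
\begin{equation}\label{eq:large}
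 B^0=\Pi_{21}^{-1}R^0\,\Pi+O(q^{2N}),\qquad
 B^-\in\bigl(1+O(q^{2N})\bigr)\,\Sigma\,\mc H .
\end{equation}
The first estimate is uniform on compact subsets of
$\C\setminus(\Delta+L)$. The second is uniform on $\partial\Delta$.
\end{lem}

\begin{proof}
Put $t=q^{2N}$. Equation \eqref{eq:X} reads
\[
 X(x)=\varkappa_1R(x-\eta)X(x-\eta)\,\varkappa_1^{-1}q^{-\Om}.
\]
On operators of degree $k$, the map $\Ad\varkappa_1$ is $t^k$ times a
map independent of $t$. We now regard $t$ as a complex parameter.

Let $\mc X$ be the complement of the discs $\Delta+\Z\om+l\eta$,
$l\ge1$. It contains $\overline\Delta$ and is stable under
$x\mapsto x-\eta$. For $x\in\mc X$, the operators $R(x-\eta)$ lie in a
compact set of operators having a Gauss decomposition. This follows
from Lemma~\ref{lem:gauss} and the form of $R(0)$ and $R(\infty)$.
Consider upper unipotent $\om$-periodic functions $X^+$ that are
uniformly close to $1$, continuous on $\mc X$, and holomorphic in its
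interior. For such a function write $RX^+=A^+A^0A^-$. For small $t$,
the right side of
\[
 X^+(x)=\varkappa_1A^+(x-\eta)\,\varkappa_1^{-1}
\]
is a contraction in the supremum norm. Its fixed point $X^+$ is
holomorphic in $t$ and equals $1$ at $t=0$. It also equals $1$ at
$z=\infty$, because $R(\infty)$ is lower. Thus $A^0=R^0$ at $t=0$, and
$A^0=q^\Om$ at $z=\infty$.

Next solve the equation
\begin{equation}\label{eq:X0}
 X^0(x)=\varkappa_1A^0(x-\eta)X^0(x-\eta)\,\varkappa_1^{-1}q^{-\Om}
\end{equation}
for a diagonal function equal to $1$ at $z=\infty$. Here
$\Ad\varkappa_1$ does not depend on $t$, and $\la$ is generic. So, as in
Lemma~\ref{lem:X}, the solution exists and is holomorphic in $t$. The
equation extends it invertibly to $\mc X$. At $t=0$ it equals $\Pi$.
For $t=q^{2N}$, the function $X^-=(X^+X^0)^{-1}X$ satisfies
\[
 X^-(x)=\Ad(\varkappa_1q^\Om)\bigl(M(x)X^-(x-\eta)\bigr)
\]
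with $M$ lower unipotent. Its value at $z=\infty$ is lower unipotent.
The recursion for its Taylor coefficients shows that $X^-$ is lower
unipotent everywhere.

Do the same for the opposite order of the factors, in which the roles
of upper and lower are exchanged. On $\C\setminus(\Delta+L)$ we obtain
\[
 B=(X^-_{21})^{-1}(X^0_{21})^{-1}\,\mathsf R\,X^0X^-,\qquad
 \mathsf R=(X^+_{21})^{-1}RX^+=R+O(t).
\]
Hence $B^0=(X^0_{21})^{-1}\mathsf R^0X^0$ and
$B^-=(X^0)^{-1}\mathsf R^-X^0X^-$. Since $X^0X^-\in\mc H$, this proves
\eqref{eq:large}.
\end{proof}

\subsubsection{The operators $J_V$}

Let $U$ be the admissible module on whose highest-weight vector $v_U$
every $\psi_i(u)$ acts by $s(u+d_ih)/s(u-d_ih)$. The weight of $v_U$ is
$\rho$. Let $D_V(x,\la)\in\End V$ be the matrix element of
$B_{VU}(x,\la)$ from $v_U$ to $v_U$. It is the restriction of $B^0$ to
$V\ox v_U$. Therefore
\begin{equation}\label{eq:Dinf}
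 D_V(x,\la^{[N]})=D_V^\infty(x)+O(q^{2N}),
\end{equation}
where $D_V^\infty$ is the restriction of $\Pi_{21}^{-1}R^0\Pi$. This
estimate is locally uniform in all $\la$, generic or not. Indeed, on
each weight space of $V\ox v_U$ the operator $\varkappa_1$ is a scalar,
and it cancels from \eqref{eq:X0}.

Put $\theta(u)=\e(-\beta u^2/2)\sigma(u)$. By \eqref{eq:Rzero}, the
eigenvalues of $D_V^\infty(x)$ are
\[
 \prod_{(j,t)\in T}\frac{\theta(x+t-d_jh)}{\theta(x+t+d_jh)}.
\]
The function $\theta(\om/2+u)$ is even and does not vanish at $u=0$. So
for $x\in\om/2+\overline\Delta$ these eigenvalues are $1+O(h^2)$. On
the other hand, $\log|q|^{-1}=2\pi\im(h/\om)$ is of order $|h|$. Put
\[
 \mathsf D(x)=D_V^\infty(x+\om/2)\ox D_W^\infty(\om/2).
\]
Since $h$ is small, there are $\varrho<1$ and $C$ such that
\begin{equation}\label{eq:rate}
 |q|^{2N}\,\|A^N\|\,\|A^{-N}\|\le C\varrho^N
\end{equation}
for $A=D_V^\infty(\om/2)$, and also for $A=\mathsf D(x)$ uniformly in
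$x\in\overline\Delta$.

We will use \eqref{eq:rate} in the following way. Suppose that
$Z_{N+1}=A^{-1}Z_NA$ for large $N$, and that $Z_N=Z+O(q^{2N})$. Then
$Z$ commutes with $A$, and $Z_N-Z=A^k(Z_{N+k}-Z)A^{-k}\to0$ as
$k\to\infty$. Hence $Z_N=Z$.

\begin{lem}\label{lem:J}
Put $D(\la)=D_V(\om/2,\la)$ and $A=D_V^\infty(\om/2)$. The limit
\[
 J_V(\la)=\lim_{N\to\infty}D(\la+h\rho)\,D(\la+3h\rho)\cdots
 D\bigl(\la+(2N-1)h\rho\bigr)A^{-N}
\]
is meromorphic and fixes the highest-weight vector. It satisfies
$J_V(\la^{[N]})=1+O(q^{2N})$ and
\begin{equation}\label{eq:J}
 J_V(\la-h\rho)^{-1}D_V(x,\la)\,J_V(\la+h\rho)=D_V^\infty(x).
\end{equation}
\end{lem}

\begin{proof}
The limit is the ordered product over $k\ge0$ of the factors
\[
 \Ad A^k\bigl(D(\la+(2k+1)h\rho)A^{-1}\bigr).
\]
By \eqref{eq:Dinf} and \eqref{eq:rate} the $k$th factor is
$1+O(\varrho^k)$. At $\la^{[N]}$ it is $1+O(q^{2N}\varrho^k)$. This
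proves the first assertions, and \eqref{eq:J} for $x=\om/2$.

Apply \eqref{eq:DYB} to $V\ox U\ox U$, and take the matrix element from
$v_U\ox v_U$ to itself. We get
\[
 D(\la-h\rho)\,D_V(x,\la+h\rho)=D_V(x,\la-h\rho)\,D(\la+h\rho).
\]
So the left side $Z(\la)$ of \eqref{eq:J} satisfies
$Z(\la+2h\rho)=A^{-1}Z(\la)A$. Also
$Z(\la^{[N]})=D_V^\infty(x)+O(q^{2N})$. By the observation before the
lemma, $Z(\la)=D_V^\infty(x)$.
\end{proof}

\subsubsection{Removal of the error terms}

Let $\mathsf B$ be the connection matrix $B$ formed with
$X\cdot\bigl(J_V(\la_1)\ox J_W(\la_2)\bigr)$ in place of $X$. The
corresponding change for $n$ factors preserves \eqref{eq:conn}. Hence
$\mathsf B$ satisfies \eqref{eq:DYB}. By Lemma~\ref{lem:J}, it also
satisfies the conclusions of Lemma~\ref{lem:large}.

\begin{lem}\label{lem:exact}
For generic $\la$ and large $N$, the Gauss factors of
$\mathsf B_N=\mathsf B(x,\la^{[N]})$ satisfy
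\begin{equation}\label{eq:exact}
 \boxed{\quad
 \mathsf B_N^0=\Pi_{21}^{-1}R^0\,\Pi,\qquad
 \mathsf B_N^-\in\Sigma\,\mc H.\quad}
\end{equation}
\end{lem}

\begin{proof}
Apply \eqref{eq:DYB} to $V\ox W\ox U$, with
$(x_1,x_2,x_3)=(x,0,-\om/2)$ and with $\la^{[N]}+h\rho$ in place of
$\la$. The matrix element from $v_U$ to $v_U$ has the form
\[
 \mc P_N\,\mathsf B_{N+1}=\mathsf B_N\,\mc Q_N .
\]
Here $\mc Q_N$ is the matrix element of $\mathsf B_{13}\mathsf B_{23}$.
Since $v_U$ has the highest weight, $\mc Q_N$ is lower. Likewise
$\mc P_N$ is upper. By \eqref{eq:J}, both have diagonal part
$\mathsf D$. They are holomorphic on $\overline\Delta$, so they lie in
$\mc H$. Uniqueness of the Gauss decomposition gives
\begin{equation}\label{eq:rec}
 \mathsf B^0_{N+1}=\mathsf D^{-1}\mathsf B^0_N\mathsf D,\qquad
 \mathsf B^-_{N+1}=\mathsf D^{-1}\mathsf B^-_N\mc Q_N .
\end{equation}
The first equation, together with \eqref{eq:large} and
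\eqref{eq:rate}, proves the formula for $\mathsf B^0_N$.

By the maximum principle, applied to the functions and their inverses,
$\mc H$ is closed in the group of continuous invertible functions on
$\partial\Delta$. The second equation in \eqref{eq:rec} and
\eqref{eq:large} show that $\Sigma^{-1}\mathsf D\Sigma$ is a uniform
limit of elements of $\mc H$. So it lies in $\mc H$. Iterating
\eqref{eq:rec} and using \eqref{eq:rate}, we find for every $k$ that
\[
 \mathsf B^-_N\in\mathsf D^k\bigl(1+O(q^{2N+2k})\bigr)\Sigma\,\mc H
 \subset\bigl(1+O(\varrho^k)\bigr)\mathsf D^k\Sigma\,\mc H
 =\bigl(1+O(\varrho^k)\bigr)\Sigma\,\mc H .
\]
Letting $k\to\infty$ completes the proof.
\end{proof}

\subsubsection{Completion of the proof}

\begin{proof}[Proof of Theorem \ref{thm:monodromy}]
By \eqref{eq:conn} it suffices to treat $n=2$. Indeed, the factors of
\eqref{eq:Psi} with indices other than $j,j+1$ are the same for both
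orders and commute with $B_{j,j+1}$. The scalar normalizations agree
because all connection matrices fix the top vector.

Put $\mc B=\Psi_{21}^{-1}R\Psi$. Since $\mm_{V(x)}=\mm_V+x\mu$,
definition \eqref{eq:Psi} gives
\[
 \mc B=\iota^{-1}\,\Xi_{21}^{-1}\,\mathsf B\,\Xi\,\iota,\qquad
 \Xi=\bigl\langle\e\bigl(\beta(\la,\mm_1+\mm_2)\bigr)\bigr\rangle\,
 \Pi^{-1}\wh\Pi .
\]
Replace a generic $\la$ by $\la^{[N]}$, with $N$ so large that
Lemma~\ref{lem:exact} applies to both bases and to both orders of the
factors. The operators $\mm_1,\mm_2$ commute with $R^0$ and $\Pi$.
Hence $\mc B^0=\iota^{-1}\wh\Pi_{21}^{-1}R^0\wh\Pi\iota$. By
\eqref{eq:Rminus}, the operator $(R^-)^{-1}(\mm_1+\mm_2)R^-$ is the
operator $\mm$ of the module $V(x)\ox W$. It is holomorphic on
$\overline\Delta$. Hence $\mc B^-\iota^{-1}\in\wh\Sigma\,\mc H$.

By Lemma~\ref{lem:local}, the factors $\mc B^0$ for the two bases are
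equal, and the lower unipotent function $Z=(\mc B^-)^{-1}(\mc B')^-$ is
holomorphic in $\Delta$. By Lemma~\ref{lem:large}, it is holomorphic
outside $\Delta+L$. By \eqref{eq:Psi-shift},
\[
 Z(x+\ell)=\e(-\chi(\ell)\La_1)\,Z(x)\,\e(\chi(\ell)\La_1),
 \qquad\ell\in L.
\]
Thus $Z$ is entire. An entry of negative degree has the same multipliers
as $\sigma(x+a)/\sigma(x)$, where $a\in(\la,\nu)+\Q h$ for some nonzero
$\nu\in\mathsf P$. As $a\notin L$, this entry is a section of a
nontrivial line bundle of degree zero on $\C/L$, and it vanishes. So
$Z=1$.

Finally, the relation $\mc B_{21}\mc B=1$ expresses $\mc B^+$ through
the lower factor for the opposite order. Thus $\mc B=\mc B'$ at all the
points $\la^{[N]}$ considered. Both sides are meromorphic in $\la$, so
they are equal.
\end{proof}

\begin{example}[a weight space of dimension two]
Let $U_i$ be the fundamental module on whose highest-weight vector $v$
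the current $\psi_i$ acts by $s(u+d_ih)/s(u-d_ih)$. We compute
$N_{U_i}$ on the weight spaces $\C v$ and $\C f_iv$. The result is
needed in Section~\ref{sec:main}. Put $Q=q^{d_i}$ and
$\kappa=\e((\la,\al_i)/\om)$. In the basis $f_iv\ox v_U$,
$v\ox f_iv_U$ we have
\begin{equation}\label{eq:R2}
 R(z)=\frac1{Qz-Q^{-1}}
 \begin{pmatrix}z-1&(Q-Q^{-1})z\\Q-Q^{-1}&z-1\end{pmatrix},\qquad
 \varkappa_1=\begin{pmatrix}\kappa^{-1}&0\\0&1\end{pmatrix},
\end{equation}
and $q^{-\Om}=Q$. The first entry of $R$ is given by \eqref{eq:Rzero}.
The others follow from the intertwining relations for $e_i$ and $f_i$.
Comparison of coefficients in \eqref{eq:X} shows that the first entry
of $X$ is
\[
 {}_2\phi_1\bigl(Q^2,p\kappa Q^2;\,p\kappa;\,p,\,pQ^{-2}/z\bigr).
\]
Watson's connection formula \cite[(4.3.2)]{GR04} gives
\[
 D_{U_i}(x,\la)f_iv=
 \frac{(p\kappa Q^2;p)_\infty(p\kappa Q^{-2};p)_\infty}
 {(p\kappa;p)_\infty^2}\,\frac{\theta(x)}{\theta(x+2d_ih)}\,f_iv.
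\]
The product in Lemma~\ref{lem:J} telescopes, so $J_{U_i}$ multiplies
$f_iv$ by $(p\kappa/Q;p)_\infty/(p\kappa Q;p)_\infty$. Further,
$\mm v=0$, $\mm f_iv=-d_ih\al_if_iv$, and
$\wh F_i[1]v=g(2d_ih)g(0)^{-1}f_iv$. Therefore $N_{U_i}$ fixes the
highest-weight vector, and it sends the vector $\wh F_i[1]v$ of
$\wh U_i$ to
\begin{equation}\label{eq:Ni}
 \e\bigl(\beta d_ih\,(d_ih-(\la,\al_i))\bigr)\,
 \frac{(p\kappa/Q;p)_\infty\,(pQ^2;p)_\infty}
 {(p\kappa Q;p)_\infty\,(p;p)_\infty}\;f_iv .
\end{equation}
\end{example}

\section{Continuation of the cocycle across the real axis}
\label{sec:main}

\subsection{The cocycle and the main theorem}\label{sec:statement}

Take $(\om,\eta)=(1,\tau)$. Let
$\gm=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in
SL_2(\Z)$ with $c>0$. The superscript $\gm$ denotes the substitution
\eqref{eq:slash}. It amounts to passing to the basis
$(\om',\eta')=(c\tau+d,a\tau+b)$.

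We consider meromorphic functions of $\tau\in\C_\gm$ and of further
variables that range over a whole affine space. A pole along a
hyperplane $\tau=\tau_0$ is called \emph{vertical}. An invertible
matrix function is called \emph{regular} if neither it nor its inverse
has a vertical pole.

\begin{thm}[Quantum modularity]\label{thm:main}
For every admissible module $V$ and every $\gm$ with $c>0$, there is a
regular weight-preserving function $G_{V,\gm}(\la,h,\tau)$ on
$\mathfrak h^*\times\C\times\C_\gm$ with the following properties. For
admissible $V_1,\ldots,V_n$ and $\im\tau>0$, put
$G_\gm=\langle G_{V_1,\gm}(\la_1)\ox\cdots\ox G_{V_n,\gm}(\la_n)\rangle$
and
\begin{equation}\label{eq:W}
 \boxed{\quad
 \mc W_\gm=X\;\e\Bigl(\frac c{c\tau+d}\sum_{j=1}^n\La_jx_j\Bigr)\,
 G_\gm\,(X^\gm)^{-1}.\quad}
\end{equation}

\emph{(a)} The function $\mc W_\gm$ extends to a regular function on
$\C^n\times\mathfrak h^*\times\C\times\C_\gm$.

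\emph{(b)} It does not depend on the asymptotic zone:
$R_{j,j+1}\mc W_\gm=\mc W_\gm^{s_j}R_{j,j+1}^\gm$.

\emph{(c)} If $\ell\in r\tau+\Z$ and $\ell\in r'(a\tau+b)+\Z(c\tau+d)$,
then
\begin{equation}\label{eq:double}
 \boxed{\quad
 \mc W_\gm(x_j+\ell)=K_j^{(r)}\,\mc W_\gm\,
 \bigl((K_j^{(r')})^\gm\bigr)^{-1}.\quad}
\end{equation}

\emph{(d)} If $\gm_1$, $\gm_2$, and $\gm_2\gm_1$ have positive lower
left entries, then
$\mc W_{\gm_2\gm_1}=\mc W_{\gm_1}(\mc W_{\gm_2})^{\gm_1}$.
\end{thm}

For $\im\tau>0$ and $h$ small for both bases, define
\begin{equation}\label{eq:Gdef}
 G_{V,\gm}=N_V\,(N'_V)^{-1}.
\end{equation}
These pairs $(h,\tau)$ form a connected open set, which we call the
\emph{initial domain}. Formula \eqref{eq:chi} with $\ell=\om'$ gives
$\beta-\beta'=c/(\om\om')$. Hence
\begin{equation}\label{eq:WPsi}
 \mc W_\gm=\Psi\,(\Psi')^{-1}
\end{equation}
on the initial domain. There (b) is Theorem~\ref{thm:monodromy}, and
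(c) follows from \eqref{eq:Psi-shift}. In (d) the three periods lie in
an open half-plane. So some $h$ is small for all three bases, and
\eqref{eq:WPsi} gives (d) on an open set.

It therefore remains to prove that \eqref{eq:WPsi} extends from the
initial domain to a regular function. The case $n=1$ then gives the
extension of $G_{V,\gm}$, whose value on the highest-weight vector is
an exponential. All the identities persist by analytic continuation.

We begin with
$\gm=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ and
write $\mc W=\mc W_\gm$, $G_V=G_{V,\gm}$. These functions do not change
when $x,\la,h,\om,\eta$ are multiplied by a common number. So we may
put $\tau=\bb^2$ and use the bases
\[
 (\om,\eta)=(\bb^{-1},\bb),\qquad(\om',\eta')=(\bb,-\bb^{-1}).
\]
The cut plane becomes the half-plane $\re\bb>0$.

\subsection{Analytic preliminaries}

\begin{lem}[Extension from a ball]\label{lem:levi}
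Let $\mc D_0\subset\mc D$ be domains in $\C$, and let $\mc U\subset\C^N$
be a ball about $0$. Every meromorphic function on
$(\C^N\times\mc D_0)\cup(\mc U\times\mc D)$ extends meromorphically to
$\C^N\times\mc D$.
\end{lem}

\begin{proof}
Expand a holomorphic function on this set in homogeneous polynomials
$f_k$ on $\C^N$. The subharmonic functions $k^{-1}\log\|f_k\|$ on
$\mc D$ are locally bounded above and tend to $-\infty$ on $\mc D_0$.
Hence they tend to $-\infty$ locally uniformly on $\mc D$. So
$\C^N\times\mc D$ is the envelope of holomorphy. By Levi's theorem, a
meromorphic function on a domain in affine space extends to the
envelope of holomorphy \cite{KaS67}.
\end{proof}

Put $M=V_1\ox\cdots\ox V_n$. We add an auxiliary admissible factor
$V_0$ in front, with coordinate $x_0=y$. The terms lower and upper now
refer to the two factors $V_0$ and $M$. The qKZ operator in the
variable $y$ is $K_0=\varkappa_0R_{0M}$, where
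$R_{0M}=R_{0n}\cdots R_{01}$. Put $y=\xi-1/(2\bb)$ and $A(\xi)=K_0$.
As $\xi\to+\ii\infty$ both $z_0$ and $z_0'$ tend to $0$. As
$\xi\to-\ii\infty$ both tend to $\infty$. Let $A_\pm$ be the
corresponding limits of $A$.

Let $\mc D$ be a disc whose closure lies in $\re\bb>0$. Let $\delta$ be
the smallest value of $\re\bb^{\pm1}$ on $\overline{\mc D}$, and put
$\epsilon=\delta/8$.

\begin{lem}[Solution in a strip]\label{lem:RH}
There is a ball $\mc U$ about $0$ in the space of $(x,\la,h)$ with the
following property. For parameters in $\mc U\times\mc D$, the problem
\[
 Y(\xi+\bb)=A(\xi)Y(\xi),\qquad Y(\bb/2)=1,\qquad
 Y(\xi)=O(e^{\delta|\xi|})
\]
has a unique holomorphic solution in the strip
$-\epsilon\le\re\xi\le\re\bb+\epsilon$. The limits
\[
 C_\pm=\lim_{\xi\to\pm\ii\infty}A_\pm^{-\xi/\bb}\,Y(\xi)
\]
exist, the powers being defined by the principal logarithm. The
functions $C_\pm$, and $Y$ for $|\re\xi|<\epsilon$, are holomorphic in
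all variables. They equal $1$ at $\la=h=0$.
\end{lem}

\begin{proof}
Let $\mc E$ be the Banach space of matrix functions that are continuous
on $|\re\xi|\le\epsilon$ and holomorphic inside, with norm
$\sup e^{-\delta|\xi|}\|f(\xi)\|$. For $f\in\mc E$, $|a|\le\epsilon$,
and $a<\re\xi<a+\re\bb$, put
\[
 (Pf)(\xi)=\frac1{2\ii\bb}\int_{\re t=a}
 \Bigl(\cot\frac{\pi(t-\xi)}{\bb}+\tan\frac{\pi t}{\bb}\Bigr)f(t)\,dt.
\]
Away from its poles the kernel is bounded. It decays with exponential
rate at least $2\pi\delta$ as $\im t$ leaves the interval between $0$
and $\im\xi$. Moving the contour gives
\[
 Pf(\xi+\bb)-Pf(\xi)=f(\xi),\qquad Pf(\bb/2)=0.
\]
To estimate $Pf(\xi)$, take $a=-\epsilon$ if $0\le\re\xi\le\epsilon$.
If $-\epsilon\le\re\xi\le0$, write $Pf(\xi)=Pf(\xi+\bb)-f(\xi)$ and take
$a=\epsilon$. In both cases the poles stay at distance at least
$\epsilon$ from the contour. Hence $P$ is an operator on $\mc E$ that
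is uniformly bounded and holomorphic for $\bb\in\mc D$. The bound
$Pf=O(e^{\delta|\xi|})$ holds in the whole wider strip.

An entire $\bb$-periodic function of growth $O(e^{2\delta|\xi|})$ is
constant. So our problem is equivalent to $Y=1+P((A-1)Y)$. By
Lemma~\ref{lem:Rq}, the function $A-1$ is uniformly small on
$|\re\xi|\le\epsilon$ if $\mc U$ is small, and it vanishes at
$\la=h=0$. The Neumann series gives the assertions about $Y$.

Put $Z=A_\pm^{-\xi/\bb}Y$ and $f(\xi)=Z(\xi+\bb)-Z(\xi)$. After
shrinking $\mc U$, both are $O(e^{2\delta|\xi|})$. The estimates for
$P$ hold for this growth as well, so $Z=Z(\bb/2)+Pf$. Since
$A-A_\pm=O(e^{-2\pi\delta|\xi|})$ as $\xi\to\pm\ii\infty$, the function
$f$ decays exponentially at that end. By dominated convergence, $Z$ has
a limit there, and the limit is holomorphic in the parameters.
\end{proof}

\subsection{The cocycle with an auxiliary factor}

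Let $\mc W_0(y)$ be the cocycle of $V_0\ox M$, and let $\mc W$ still
denote the cocycle of $M$. On the subspace where $V_0$ has weight $\mu$
and $M$ has weight $\nu$, put
\begin{equation}\label{eq:calG}
 \mc G=G_{V_0}(\la+h\nu)\ox\mc W(\la-h\mu).
\end{equation}

\begin{lem}\label{lem:aux}
The function $\mc W_0\,\mc G^{-1}$ extends from the initial domain to a
regular function. So does $\mc G\,(R'_{0M})^{-1}\mc G^{-1}$.
\end{lem}

\begin{proof}
\emph{Poles and growth.}
Let $\im\bb>0$, and let the other parameters be generic and in $\mc U$.
Property (b) gives two expressions
\begin{equation}\label{eq:two}
 \mc W_0=X_\pm\,\e\Bigl(\sum_{j=0}^n\La_j^\pm x_j\Bigr)\,G_\pm\,
 (X'_\pm)^{-1}.
\end{equation}
The sign $-$ refers to the order $V_0,M$, and $X_-$ is its matrix $X$.
The sign $+$ refers to the order $M,V_0$, and $X_+$ is $R_{0M}^{-1}$
times its matrix $X$. The matrices $G_\pm$ preserve every $\mu_j$ and
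do not depend on $x_0,\ldots,x_n$.

As functions of $y$, the four matrices $X_\pm,X'_\pm$ and their
inverses can have poles only at points
\[
 y=x_j+kh+l\bb+r\bb^{-1},\qquad 1\le j\le n,
\]
with $l,r\in\Z$ and with $k$ a bounded integer. The matrices $X_-,X'_-$
are holomorphic and invertible near $y=-\ii\infty$, and $X_+,X'_+$ are
so near $y=+\ii\infty$. By their difference equations in $y$, a
singularity of $X_-$ requires $l\ge1$, and one of $X'_-$ requires
$r\le-1$. A singularity of $X_+$ requires $l\le0$, and one of $X'_+$
requires $r\ge0$. Both expressions \eqref{eq:two} can therefore be
singular only if $l\ge1,\ r\ge0$ or $l\le0,\ r\le-1$. For small $\mc U$
these points lie outside the strip of Lemma~\ref{lem:RH}.

By \eqref{eq:two}, the function $\mc W_0$ is $O(e^{\delta|\xi|})$ in
this strip, and it satisfies $\mc W_0(y+\bb)=K_0\mc W_0(y)$. Let $y_*$
be the point $\xi=\bb/2$. Uniqueness in Lemma~\ref{lem:RH} gives
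\begin{equation}\label{eq:YC}
 Y=\mc W_0(y)\,\mc W_0(y_*)^{-1},\qquad
 C_\pm=T_\pm\,\mc W_0(y_*)^{-1}.
\end{equation}
Here $T_\pm=\lim A_\pm^{-\xi/\bb}\mc W_0$. It is obtained from
\eqref{eq:two} by replacing $X_\pm,X'_\pm$ with their values at
$y=\pm\ii\infty$ and putting $\xi=0$ in the exponential. By
Lemma~\ref{lem:X}(b), $T_+$ is upper and $T_-$ is lower. The diagonal
part of $T_-$ is $\mathsf E\,\mc G$, where $\mathsf E$ acts on each
block $(\mu,\nu)$ as the exponential of a polynomial in
$x,\la,h,\bb^{-1}$.

\medskip
\noindent\emph{Continuation of $Y$ and $C_\pm$.}
The equality of the two right sides of \eqref{eq:two}, for all
$x_0,\ldots,x_n$, is a linear system for the pair $(G_+,G_-)$. Its
coefficients are meromorphic for all $\la$ and $h$, and for
$\re\bb>0$, $\im\bb>0$. The system has an invertible solution over the
initial domain. By linear algebra it has an invertible solution over
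the field of its coefficients. The argument for \eqref{eq:YC} used only
\eqref{eq:two}, so it applies to this solution too. Consequently $Y$
and $C_\pm$ extend meromorphically to all $\xi,x,\la,h$ when
$\im\bb>0$.

Now apply Lemma~\ref{lem:levi} to discs $\mc D$ exhausting the
half-plane. It shows that $Y$ and $C_\pm$ are meromorphic for all
$\xi,x,\la,h$ and all $\re\bb>0$. For each $\bb$ they are holomorphic
and equal to $1$ at the origin of the other variables. So they are
regular, and so are the Gauss factors of $C_+C_-^{-1}$.

\medskip
\noindent\emph{Conclusion.}
We return to $\mc W_0$ on the initial domain. Since
$C_+C_-^{-1}=T_+T_-^{-1}$, the lower Gauss factor of this matrix is
$\mathsf E\,\mc G\,T_-^{-1}$. Therefore
\[
 \mc W_0\,\mc G^{-1}=Y\,C_-^{-1}\,
 (\mathsf E\,\mc G\,T_-^{-1})^{-1}\,\mathsf E
\]
is a product of regular functions. Call it $\mc Y(y)$. The equation
$\mc W_0(y-\bb^{-1})=\mc W_0(y)(K_0')^{-1}$ gives
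\[
 \mc G\,(K_0')^{-1}\mc G^{-1}=\mc Y(y)^{-1}\,\mc Y(y-\bb^{-1}).
\]
The second assertion follows, because $\varkappa_0'$ commutes with
$\mc G$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{The auxiliary module.}
Take $V_0=U_i$ as in the example of Section~\ref{sec:monodromy}. Its
weight spaces of weights $\varpi_i$ and $\varpi_i-\al_i$ are the lines
$\C v$ and $\C f_iv$. By \eqref{eq:Ni}, the operator $G_{U_i}$ fixes
$v$. It multiplies $f_iv$ by an exponential times
\[
 \frac{\Phi\bigl((\la,\al_i)-d_ih\bigr)\,\Phi(2d_ih)}
 {\Phi\bigl((\la,\al_i)+d_ih\bigr)\,\Phi(0)},\qquad
 \Phi(u)=\frac{(p\,\e(\bb u);p)_\infty}{(p'\,\e(u/\bb);p')_\infty}.
\]
The function $\Phi(u)$ is Faddeev's quantum dilogarithm evaluated at
$\ii u+\ii(\bb-\bb^{-1})/2$. It is meromorphic for all $u$ and
$\re\bb>0$, and it is holomorphic and nonzero at $u=0$; see
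\cite{F95,GW22}. Thus $G_{U_i}$ is regular on these two lines.

Define $\mathsf W(\la)$ to be $\mc W(\la+h\nu)$ on the weight space of
$M$ of weight $\nu$. Let $\mc L(y)\in\End M$ be one of the four matrix
elements of $(R'_{0M})^{-1}$ between the vectors $v$ and $f_iv$. On a
subspace of $U_i\ox M$ of total weight $\mu+\nu$, replace $\la$ by
$\la+h(\mu+\nu)$ in \eqref{eq:calG}. The second factor becomes
$\mathsf W(\la)$. By Lemma~\ref{lem:aux}, every function
\begin{equation}\label{eq:WLW}
 \mathsf W\,\mc L(y)\,\mathsf W^{-1}
\end{equation}
extends meromorphically with no vertical poles.

\medskip
\noindent\emph{Simplicity.}
Fix $\bb_0$ with $\re\bb_0>0$, and take generic $x$ and $h$. Then
$M=V_1(z_1')\ox\cdots\ox V_n(z_n')$ is a simple $U_{q'}$-module. Let
$\mc A\subset\End M$ be generated by the weight projectors and by the
operators $\mc L(y)$, for all $i$ and generic $y$.

By unitarity, the $\mc L(y)$ are matrix elements of the $R$-matrix of
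$M\ox U_i(y)$. The limits $y\to\pm\ii\infty$ show that $\mc A$ contains
$e_i$ and $f_i$ for $i\in I$; see Subsection~\ref{sec:R}. The matrix
element from $v$ to $v$ is a restriction of the diagonal Gauss factor.
By \eqref{eq:Rzero}, conjugation by it sends $f_i=F_i[1]$ to
\[
 F_i\Bigl[\frac{s(t-y-d_ih)}{s(t-y+d_ih)}\Bigr],
\]
where $s$ and $F_i$ refer to the period $\om'$. Expansion at
$y=\pm\ii\infty$ gives $x^-_{i,r}\in\mc A$ for all $r$. Together with
the $e_i$ and $k_i^{\pm1}$, these elements generate $U_{q'}$. By
Burnside's theorem, $\mc A=\End M$.

It follows that every matrix unit $\mathsf e$ is a linear combination
of words in the weight projectors and in finitely many generic values
of the $\mc L$, with meromorphic coefficients that have no pole along
$\bb=\bb_0$. By \eqref{eq:WLW}, the function
$\mathsf W\mathsf e\mathsf W^{-1}$ extends meromorphically with no pole
along $\bb=\bb_0$. The operator $\mathsf W$ preserves weights and fixes
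the top vector. Taking for $\mathsf e$ the matrix units in the column
and in the row of the top vector, we obtain all entries of $\mathsf W$
and of $\mathsf W^{-1}$. As $\bb_0$ is arbitrary, $\mc W$ is regular.

\medskip
\noindent\emph{Arbitrary $\gm$.}
This step parallels \cite[Theorem~1.2]{GW22}. The matrix $\Psi$ does
not change when $\eta$ is replaced by $\eta+\om$. So it depends only on
the primitive vector $\om\in L$, and we denote it by $\Psi[\om]$. Take
the nonzero lattice points in the real cone spanned by $1$ and
$c\tau+d$. The lattice points on the compact part of the boundary of
their convex hull form a chain
\[
 1=\om_0,\ \om_1,\ \ldots,\ \om_k=c\tau+d
\]
in which each pair $(\om_{l-1},\om_l)$ is a basis. If $h/\om_0$ and
$h/\om_k$ have positive imaginary parts, then so do all $h/\om_l$. For
small $h$, formula \eqref{eq:WPsi} expresses $\mc W_\gm$ as the ordered
product of the functions $\Psi[\om_{l-1}]\Psi[\om_l]^{-1}$. We have
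shown that the $l$th factor is regular for
$\om_l/\om_{l-1}\notin(-\infty,0]$. For $\tau\in\C_\gm$ the numbers $1$
and $c\tau+d$, and with them all $\om_l$, lie in an open half-plane
bounded by a line through $0$. So this condition holds for every $l$,
and $\mc W_\gm$ is regular. By Subsection~\ref{sec:statement}, the
theorem is proved.
\end{proof}

\section{Roots of unity, the unit circle, and the shift of
\texorpdfstring{$\lowercase{q}$}{q}}\label{sec:consequences}

Throughout this section $V_1,\ldots,V_n$ are admissible and
$(\om,\eta)=(1,\tau)$.

\subsection{Roots of unity and power maps}

Let $\zeta=\e(k/m)$ with $k$ and $m\ge1$ coprime. Choose $c>0$ and $d$
with $ck+dm=1$, and put
$\gm=\left(\begin{smallmatrix}m&-k\\c&d\end{smallmatrix}\right)$. At
$\tau=k/m$ we have $c\tau+d=1/m$, so this point lies in $\C_\gm$. With
$\varepsilon=\tau-k/m$,
\[
 z_j^\gm=z_j^m+O(\varepsilon),\quad
 q^\gm=q^m+O(\varepsilon),\quad
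 \varkappa^\gm=\varkappa^m+O(\varepsilon),\quad
 p^\gm=p^{m^2}+O(\varepsilon^2).
\]

\begin{cor}[Reduction to the step $1$]\label{cor:roots}
\emph{(a)} For generic $x,\la,h$, the matrices $\mc W_\gm$ and $G_\gm$
are convergent power series in $\varepsilon$ with invertible constant
terms. For $\im\varepsilon>0$,
\[
 X=\mc W_\gm\,X^\gm\,G_\gm^{-1}\,
 \e\Bigl(-\frac c{c\tau+d}\sum_j\La_jx_j\Bigr).
\]

\emph{(b)} There is an invertible weight-preserving matrix $W$,
rational in $z,q,\varkappa$, such that
\begin{equation}\label{eq:curv}
 \boxed{\quad
 K_j^{(m)}(z;\zeta,q,\varkappa)=W\,K_j(z^m;1,q^m,\varkappa^m)\,W^{-1},
 \qquad j=1,\ldots,n.\quad}
\end{equation}
\end{cor}

\begin{proof}
Part (a) is \eqref{eq:W} together with regularity at $\tau=k/m$. For
(b), apply \eqref{eq:double} with $\ell=m\tau-k$. Then $r=m$ and
$r'=1$. At $\tau=k/m$ the shift $\ell$ vanishes, and we obtain
\eqref{eq:curv} with $W=\mc W_\gm|_{\tau=k/m}$. The equations for $W$
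are linear with rational coefficients. Since they have an invertible
meromorphic solution, they have an invertible rational one.
\end{proof}

Thus the $m$-step transports have the same joint spectrum,
multiplicities, and Jordan structure as the commuting spin-chain
Hamiltonians $K_j(z^m;1,q^m,\varkappa^m)$, for generic $z,q,\varkappa$.

\begin{example}[the case $m=2$]
For the matrices \eqref{eq:R2} and $K_1=\varkappa_1R$, a direct
calculation gives
\[
 \operatorname{tr}\bigl(K_1(-z)K_1(z)\bigr)
 =(1+\kappa^{-2})\,\frac{z^2-1}{Q^2z^2-Q^{-2}}.
\]
This is the trace of $K_1$ at $(z^2,Q^2,\kappa^2)$, as \eqref{eq:curv}
requires.
\end{example}

\begin{rem}
We have proved Theorem~\ref{thm:main} for finite-dimensional modules,
whereas \cite{V26,TV26} use $\slt$ Verma modules. The equality of
characteristic polynomials implied by \eqref{eq:curv} carries over to
that setting. On a subspace of fixed degree, both polynomials depend
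rationally on $q$ raised to the highest weights, and they agree when
the highest weights are large integers. Part (a) of
Corollary~\ref{cor:roots} keeps $q$ and $\varkappa$ fixed. It concerns a
different regime from the limits in \cite{V26}, where they tend to $1$.
\end{rem}

\subsection{Steps on the unit circle}

Let $S=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$.

\begin{cor}[Solutions for $|p|=1$]\label{cor:circle}
Let $\tau>0$ be real, and let $(\la,h)$ lie outside a proper analytic
subset depending on $\tau$. Then $\mc W_S$ is a fundamental solution of
the qKZ equations with step $p=\e(\tau)$, meromorphic in $x\in\C^n$. It
satisfies
\[
 \mc W_S(x_j+\tau)=K_j\,\mc W_S,\qquad
 \mc W_S(x_j-1)=\mc W_S\,(K_j^S)^{-1}.
\]
\end{cor}

\begin{proof}
Restrict Theorem~\ref{thm:main} to the given $\tau$, and take
$\ell=\tau$ and $\ell=-1$ in \eqref{eq:double}.
\end{proof}

The second equation identifies the monodromy around $z_j=0$. It is
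given by the qKZ operator of the same modules, with quantum-group
parameter $\e(h/\tau)$, twist $\e(\la/\tau)$, and step $\e(-1/\tau)$.

\subsection{The shift of the quantum-group parameter}

\begin{cor}[Periodicity in $q$]\label{cor:shift}
Let $0<|p|<1$, and let $q,\varkappa$ be generic. There is an invertible
matrix $A(z)$, rational in $z$, such that
\[
 K_j(z;p,pq,\varkappa)=A(pz_j)\,K_j(z;p,q,\varkappa)\,A(z)^{-1},
 \qquad j=1,\ldots,n.
\]
\end{cor}

\begin{proof}
Put $A=\mc W_S(h+\tau)\,\mc W_S(h)^{-1}$. The required equations follow
from \eqref{eq:double}. The shift $h\mapsto h+\tau$ does not change
$X^S$. Hence
\[
 A=X(h+\tau)\,\prod_{j<k}(z_j/z_k)^{\Om_{jk}}\;
 G_S(h+\tau)\,G_S(h)^{-1}X(h)^{-1}.
\]
The exponents are integers, so $A$ is meromorphic in $w\in\C^{n-1}$. By
Theorem~\ref{thm:main}(b), the same holds in the coordinates $w$
belonging to every order of the factors. These $n!$ charts cover the
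permutohedral toric variety, which is projective. Therefore $A$ is
rational.
\end{proof}

\end{document}
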